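# Finiteness theorems for Hyodo–Kato stacks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Hyodo–Kato cohomology of a quasi-compact rigid space over a $p$-adic field is finite dimensional, with coefficients in any perfect complex on its Hyodo–Kato stack. The same holds for smooth spaces over local fields of characteristic $p$. We also show that, in characteristic zero, vector bundles on Hyodo–Kato stacks are automatically quasi-unipotent around a puncture. We deduce that constructible complexes on the Hyodo–Kato stacks of algebraic varieties over a $p$-adic field are stable under the six operations. As an application, the connection attached to a de Rham $\mathbb Q_p$-local system has finite dimensional overconvergent cohomology on every quasi-compact open subspace.

## 1. Introduction

Fix a prime $p$.

### 1.1. Finiteness on quasi-compact spaces

Anschütz, Bosco, Le Bras, Rodríguez Camargo and Scholze [ABLRS25] attach to a rigid space $X$ its Hyodo–Kato stack $X^{\rm HK}$, the analytic de Rham stack of its relative Fargues–Fontaine curve. When $X$ is the spectrum of a finite extension $K/\mathbb Q_p$, they identify vector bundles on $X^{\rm HK}$ with $(\varphi,N,\mathrm{Gal}_K)$-modules. Vector bundles on $X^{\rm HK}$ are thus the natural counterpart, for $\ell=p$, of lisse $\ell$-adic sheaves.

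A theory of coefficients needs finiteness theorems. These are proved in [ABLRS25, Corollary 6.3.2] for proper smooth morphisms, and the case of quasi-compact spaces is left there for later work. It is not formal. The de Rham stack of an affinoid need not be cohomologically smooth, and a connection on the overconvergent unit circle can have infinite dimensional cohomology [ABLRS25, Remark 5.1.9].

**Theorem 1.1.1** (§5.3). *Let $K$ be a non-archimedean local field of residue characteristic $p$, and $f\colon X\to\mathcal M(K)$ a quasi-compact rigid space. If $K$ has characteristic $p$, assume that $X$ is smooth. Then*
$$f^{\rm HK}_*\colon D(X^{\rm HK})\to D(K^{\rm HK})$$
*preserves perfect complexes.*

**Corollary 1.1.2** (§5.3). *Let $K/\mathbb Q_p$ be finite.*

1. *If $X$ is quasi-compact and $\mathcal E$ is perfect on $X^{\rm HK}$, the cohomology sheaves $H^i_{\rm HK}(X,\mathcal E)$ of $f_*^{\rm HK}\mathcal E$ are finite dimensional $(\varphi,N,\mathrm{Gal}_K)$-modules.*
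2. *Let $X'$ be smooth and partially proper, $\mathbb L$ a de Rham $\mathbb Q_p$-local system on $X'$, and $X\subset X'$ a quasi-compact open subspace with its induced dagger structure $X^\dagger$. Then $H^i_{\rm dR}(X^\dagger,D_{\rm dR}(\mathbb L))$ is finite dimensional. It is the de Rham fiber of a $(\varphi,N,\mathrm{Gal}_K)$-module.*

**Remark 1.1.3.** The closest earlier results are the following.

- For constant coefficients, finiteness is due to Große-Klönne [GK02] for de Rham cohomology. See [CN25] and [LBV23] for Hyodo–Kato cohomology and its version over the Fargues–Fontaine curve. On curves, index theorems hold for general connections under non-Liouville hypotheses [CM97], [PP24].
- For overconvergent $F$-isocrystals on varieties in characteristic $p$, finiteness is Kedlaya's theorem [Ked06]. Qin [Qin26] has reproved it for smooth varieties using stacks, and Liu [Liu26] treats varieties over Laurent series fields. In Qin's setting, Frobenius spreads a coefficient object from an affinoid to the whole analytification. This is not possible here, because Frobenius fixes the underlying space of $X$.

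### 1.2. Punctures and the six operations

For non-proper algebraic varieties one must control coefficients at infinity. In characteristic zero, no regularity condition has to be imposed. Let $\mathbb D^\times$ be the punctured open unit disc.

**Theorem 1.2.1** (Theorem 6.2.1). *Let $S$ be a smooth quasi-compact rigid space over a finite extension of $\mathbb Q_p$, and $\mathcal E$ a vector bundle on $(S\times\mathbb D^\times)^{\rm HK}$. After shrinking the disc and pulling back along $x\mapsto x^N$ for some $N\ge1$, the bundle $\mathcal E$ is a successive extension of vector bundles pulled back from $S^{\rm HK}$.*

Let $X$ be a separated scheme of finite type over a finite extension $K/\mathbb Q_p$. An object of $D(X^{\rm an,HK})$ is *constructible* if it is perfect on each stratum of a finite algebraic stratification.

**Theorem 1.2.2** (§6.3). *Constructible objects are stable under $f^*$, $f_*$, $f_!$, $f^!$, $\otimes$ and $\underline{\rm Hom}$.*

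**Remark 1.2.3.**

- For finite étale covers, Theorem 1.2.1 goes back to Gabber and Lütkebohmert [Lüt93]; see also Ramero [Ram05]. We follow their idea that a bounded convex ramification function must become constant.
- Regularity of $D_{\rm dR}(\mathbb L)$ is proved in [DLLZ23] when $\mathbb L$ has a $\mathbb Z_p$-lattice. Theorem 1.2.1 needs no lattice, and no local system.
- Du [Du26] has proved a local monodromy theorem for de Rham local systems at every point of a smooth rigid space. Theorem 1.2.1 concerns a missing divisor instead. We do not use his results.
- We do not treat singular spaces in characteristic $p$, nor nearby cycles over $\mathcal O_K$. We also do not address the question on finite étale covers in [ABLRS25, Remark 7.5.6].

### 1.3. The method

The proof of Theorem 1.1.1 has a formal part and an analytic part.

The formal part adapts Deligne's induction over coordinate projections [Del77]. By induction, the cohomology of an affinoid is finite up to the contribution of finitely many residue classes. Deligne would conclude using a compactification, but our coefficients do not extend to one. We conclude instead with a Cartan–Serre argument, since residue classes lie in the interior.

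This leaves a statement about thin relative annuli. By tilting, it becomes a statement about a Frobenius-equivariant family of differential equations over a cone of radii. Frobenius preserves no individual member of the family. Nevertheless it makes the radii of convergence homogeneous on the cone and the Christol–Mebkhout exponents rational, and this suffices.

### 1.4. Plan of the paper

Section 2 contains the formal arguments about Hyodo–Kato stacks. Section 3 collects what is needed about differential modules. Section 4 studies relative annuli in characteristic $p$. Theorem 1.1.1 is proved in Section 5, and Theorems 1.2.1 and 1.2.2 in Section 6.

### 1.5. Conventions and notations

Rigid spaces are separated and are viewed as arc-stacks. Topological terms refer to Berkovich spaces, so a quasi-compact rigid space is compact.

We put $\mathcal D(X)=D(X^{\rm HK})$ and omit HK from the names of functors. An *HK bundle* on $X$ is a vector bundle on $X^{\rm HK}$. For $W\subset X$ locally closed, $\mathcal E_W$ is the restriction of $\mathcal E$ to $W$, extended by zero. The closed unit polydisc is $\mathbb B^r$.

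## 2. Generalities on Hyodo–Kato stacks

We recall the results of [ABLRS25] that we use, and prove a criterion for perfectness.

### 2.1. Recollections

The references in the following list are to [ABLRS25].

**(H1)** The stack $X^{\rm HK}$ depends only on the arc-stack $X$ over $\mathbb F_p$. Its formation commutes with fiber products and cofiltered limits, and sends arc-covers to epimorphisms. Open-closed decompositions give excision triangles (Theorem 5.6.6, Remark 6.1.11).

**(H2)** Morphisms of rigid spaces, their base changes, and pro-finite étale covers are $!$-able. Those which are quasi-compact and separated are cohomologically proper. Smooth morphisms without boundary are cohomologically smooth (Theorem 6.3.1).

**(H3)** Dualizable objects are perfect, and perfectness descends along arc-covers (Proposition 3.3.5, Lemma 4.2.11). Perfect complexes on a de Rham stack have a $t$-structure whose heart consists of the vector bundles, and pullbacks are $t$-exact (Proposition 5.4.10).

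**(H4)** For a smooth dagger space $Z$, the map $Z\to Z^{\rm dR}$ is an epimorphism. Vector bundles on $Z^{\rm dR}$ are vector bundles with integrable connection, and their cohomology is de Rham cohomology (§4.7, Remark 5.2.3). Direct images along a relative closed annulus are computed by the overconvergent relative de Rham complex; this follows from $\mathbb G_m^{\rm dR}=\mathbb G_m/\mathbb G_m^\dagger$ and the resolution in the proof of Lemma 5.1.2.

We will use two consequences repeatedly.

First, let $g$ be the limit of a tower of finite étale covers $g_j$. Then $g_*g^*F=\varinjlim g_{j*}g_j^*F$, and normalized traces make each term a direct summand.

Second, let $g$ be finite étale. Then $G$ is a direct summand of $g^*g_*G$. Hence $g_*$ is conservative, and it preserves and detects perfectness.

The next lemma is implicit in the proof of [ABLRS25, Proposition 5.4.10].

**Lemma 2.1.1.**

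1. *Let $Z_0$ be a qcqs arc-stack over $\mathbb Q_p$ which is quasi-pro-étale over an affine space. Let $Z=\varprojlim Z_j$ for a tower of closed immersions or finite étale maps. Then $\mathrm{VB}(Z^{\rm dR})=\varinjlim\mathrm{VB}(Z_j^{\rm dR})$.*
2. *An HK bundle on a closed subset of an affinoid extends to a neighborhood of that subset.*

*Proof.* By [ABLRS25, Remark 5.4.12], $Z_0^{\rm dR}$ is the realization of $\mathrm{GSpec}(B^\bullet)$ for static, strictly totally disconnected rings $B^\bullet$. The pullback of $Z_j^{\rm dR}$ is represented by ind-finite étale algebras $B_j^\bullet$, and that of $Z^{\rm dR}$ by $\varinjlim_jB_j^\bullet$. Finite projective modules, and descent data on them, commute with this colimit. This proves (1).

For (2), choose a quasi-pro-étale cover of the affinoid by a strictly totally disconnected perfectoid space. Choose also a compact fundamental domain for Frobenius. These express the category of HK bundles as a finite limit of categories to which (1) applies. ∎

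### 2.2. A Cartan–Serre criterion

**Lemma 2.2.1.** *Let $f\colon U_1\to S$ be smooth without boundary. Let $U_0\subset Z\subset U_1$, with $U_0$ open, and with $Z$ closed and quasi-compact over $S$. Let $\mathcal E$ be perfect on $U_1$. Suppose that a morphism $P\to Q$ in $\mathcal D(S)$ has perfect cone and factors through*
$$f_!\mathcal E_{U_0}\to f_!\mathcal E_{U_1}.$$
*Then $P$ and $Q$ are perfect.*

*Proof.* Fix $G\in\mathcal D(S)$, and let
$$\Phi(R)=\mathrm{cone}\big(R^\vee\otimes G\to\underline{\rm Hom}(R,G)\big).$$
This is an exact contravariant functor which kills perfect objects. Hence $\Phi(Q)\to\Phi(P)$ is an isomorphism.

Put $\mathcal F=\mathcal E^\vee\otimes f^!1$, and let $f_Y$ be the restriction of $f$ to $Y\subset U_1$. By cohomological smoothness, $\Phi(f_!\mathcal E_{U_i})$ is the value at $Y=U_i$ of
$$\mathrm{cone}\big(f_{Y*}\mathcal F\otimes G\to f_{Y*}(\mathcal F\otimes f_Y^*G)\big).$$
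This cone is functorial in $Y$, and it vanishes for $Y=Z$ by the projection formula. So $\Phi(Q)\to\Phi(P)$ is also zero.

Thus $\Phi(P)=\Phi(Q)=0$ for every $G$, which means that $P$ and $Q$ are dualizable. ∎

Fix a pseudo-uniformizer $t$ of the base field. For an interval $I\subset\mathbb R$, let $A_I$ be the annulus $\{|x|=|t|^a,\ a\in I\}$. Let $\pi\colon S\times A_I\to S$ be the projection.

**Definition 2.2.2.** Let $I$ be open. An HK bundle $\mathcal E$ on $S\times A_I$ is *radially constant* if $\pi_!\mathcal E_{S\times A_J}=0$ for every half-open interval $J$ with compact closure in $I$.

Since $\pi_!$ commutes with colimits, the vanishing then holds for every half-open $J\subset I$.

**Corollary 2.2.3.** *If $\mathcal E$ is radially constant and $a\in I$, then $\pi_*\mathcal E\cong\pi_*\mathcal E_{S\times A_{\{a\}}}$. This object is perfect, and its formation commutes with base change.*

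*Proof.* Restriction from a closed subannulus to one of its circles is an isomorphism on $\pi_*$. Passing to the limit gives the first claim, and proper base change gives the last.

For $b<a$ in $I$, excision gives $\pi_!\mathcal E_{S\times A_{(b,a)}}\cong\pi_*\mathcal E_{S\times A_{\{a\}}}[-1]$. The left side does not change when $(b,a)$ is enlarged, so it is perfect by Lemma 2.2.1. ∎

## 3. Differential modules on annuli

### 3.1. Classical results

Let $L$ be a complete extension of $\mathbb Q_p$. Let $F_w$ be the completion of $L(\xi)$ for the Gauss norm with $|\xi|=e^{-w}$. Put
$$\theta=\xi\partial_\xi,\qquad D_j=\binom{\theta}{j}=\frac{\xi^j\partial_\xi^j}{j!},\qquad c=\frac{\log p}{p-1}.$$

For a differential module $V$ of rank $n$ over $F_w$, write its intrinsic subsidiary radii as $e^{-f_i}$, with $f_1\ge\dots\ge f_n\ge0$. They do not change under duality or extension of $L$. A module on an annulus is *Robba* if $f_1=0$ for all $w$.

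We use the following facts from [Ked10].

**(D1)** The module $V$ is a direct sum of modules on which all the $f_i$ are equal. Its horizontal sections on the generic open disc of relative radius $r\le1$ form a space of dimension $\#\{i: f_i\le-\log r\}$. If $G_j$ is the matrix of $D_j$ on a basis, then $\limsup\frac1j\log|G_j|\le f_1$, and $|G_j|=O(j^{n-1})$ when $f_1=0$ (§§10.6, 11.9, 18.2).

**(D2)** Let $v$ be a cyclic vector, with a nontrivial relation $\sum_{i=0}^ng_i\theta^iv=0$. Then the $f_i$ exceeding $c$ are determined by the $|g_i|$ (§6.5).

**(D3)** Let $\psi(\xi)=\xi^p$. Then $f_1(\psi^*V)\le\max(f_1/p,\,f_1-\log p)$, and $f_i(\psi^*V)=f_i/p$ for all $i$ if $f_1<pc$. The functor $\psi_*$ replaces each $f_i<c$ by $pf_i$ together with $p-1$ copies of $pc$. It replaces each $f_i\ge c$ by $p$ copies of $f_i+\log p$ (§§10.3–10.5).

**(D4)** On a closed annulus, $f_1+\dots+f_k$ is a convex function of $w$ with finitely many affine pieces, whose slopes lie in $\frac1{n!}\mathbb Z$ (§11.3).

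**(D5)** On an open annulus, suppose that $f_1+\dots+f_k$ is affine and that $f_k>f_{k+1}$ everywhere. Then the module has a unique direct sum decomposition separating $f_1,\dots,f_k$ from the other $f_i$ (§12.4).

**(D6)** Assume $\mu_{p^\infty}\subset L$. On a Robba module, $\zeta\in\mu_{p^\infty}$ acts by $\zeta^*=\sum(\zeta-1)^jD_j$. An *exponent* is a tuple $\alpha\in\mathbb Z_p^n$ for which there are sections $v_{m,i}$, on a closed subannulus of positive width, satisfying
$$\zeta^*v_{m,i}=\zeta^{\alpha_i}v_{m,i}\ \ (\zeta\in\mu_{p^m}),\qquad |v_{m,i}|_w\le p^{O(m)},\qquad |v_{m,1}\wedge\dots\wedge v_{m,n}|_w\ge p^{-O(m)}.$$
Exponents exist and are unique up to weak equivalence. If $\alpha$ is weakly equivalent to $p\alpha$, it is rational. If $\alpha\in\mathbb Z^n$, the module has a basis on the open annulus in which $\theta$ has a constant nilpotent matrix (§§13.4–13.6, after [CM97] and [Dwo97]).

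### 3.2. Inverting $\theta$, and a formula for the radii

For $0<r<1$, let $\mathscr D_r$ be the ring of operators $\sum a_jD_j$ with $a_j\in F_w$ and $|a_j|r^{-j}\to0$. It is a Banach ring for the norm $\max|a_j|r^{-j}$, and it acts on $F_w$. The first lemma is a form of an argument of Robba [Rob75].

**Lemma 3.2.1.** *Let $\theta$ act on coordinate columns of $V$ as $\theta+N$. If $f_n>-\log r$, then $\theta+N$ is invertible in $M_n(\mathscr D_r)$. Conversely, invertibility implies $f_n>0$.*

*Proof.* Continuous left $F_w$-linear forms on row vectors in $\mathscr D_r^n$ correspond to columns $y$ of bounded functions on the generic open disc of relative radius $r$. The form attached to $y$ sends $Q$ to the value of $Qy$ at the center. It kills $\mathscr D_r^n(\theta+N)$ exactly when $y$ is horizontal. Together with (D1), this gives the converse.

Assume $f_n>-\log r$. Then there is no such nonzero $y$. By the Hahn–Banach theorem for spaces of countable type, $\mathscr D_r^n(\theta+N)$ is dense. So $|Q(\theta+N)-1|<1$ for some matrix $Q$, and $\theta+N$ has a left inverse.

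The same applies to the operator $\theta-N^t$ of the dual module. Transposition together with the isometric anti-automorphism $\theta\mapsto-\theta$ turns its left inverse into a right inverse of $-(\theta+N)$. ∎

**Lemma 3.2.2.** *Let $\mu_{k,m}$ be the largest absolute value of a $k\times k$ minor of $(G_0|G_1|\cdots|G_m)$. Then*
$$f_1+\dots+f_k=\lim_{m\to\infty}\tfrac1m\log\mu_{k,m}.$$

*Proof.* Let $\Lambda$ be the lattice spanned by the basis $e_1,\dots,e_n$. Let $\Lambda_m$ be the lattice spanned by the $D_je_i$ with $j\le m$. By the Leibniz rule, $\Lambda_m$ contains $D_j\Lambda$ for $j\le m$. A change of basis therefore changes $\mu_{k,m}$ by a bounded factor.

By (D1) we may thus treat each summand separately, and assume that all $f_i$ equal $f$. We must show that every elementary divisor of $\Lambda_m$ relative to $\Lambda$ has size $e^{mf+o(m)}$. The upper bound is in (D1), and the lower bound is trivial if $f=0$.

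Let $e^{-f}<r<1$. The column $e=(e_i)$ is killed by $\theta-N^t$. Truncating the inverse of this operator gives a relation $e=Qe$, where $Q$ has finite order $d$ and norm at most $1/2$.

Split each operator as $P=P^{<m}+P^{\ge m}$ according to the index $j$ of $D_j$. Define $P_0=1$ and $P_{i+1}=P_i^{<m}Q$. Then $P_i$ has order less than $m+d$ and norm at most $2^{-i}$. Hence
$$e=\sum_iP_i^{\ge m}e=\sum_{m\le j<m+d}C_jD_je,\qquad |C_j|\le r^j.$$
So every elementary divisor of $\Lambda_{m+d}$ is at least $r^{-m}$. Let $r$ decrease to $e^{-f}$. ∎

## 4. Relative annuli in characteristic $p$

In this section $K=\mathbb F_p((t))$. Let $h\in\mathbb F_p[s_1,\dots,s_m]$ be a nonzero multiple of $s_1\cdots s_m$, and put
$$S=\{|h|=1\}\subset\mathbb B^m_K.$$
To *shrink* $S$ is to replace $h$ by a nonzero multiple. Let $\bar I$ be a compact interval and $\mathcal E$ an HK bundle of rank $n$ on $S\times A_{\bar I}$. Our aim is Proposition 4.2.2, a criterion for radial constancy.

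### 4.1. Decompletion

Let $H$ be the lift of $h$ with Teichmüller coefficients. Let $\Sigma=\{|H(\sigma)|=1\}\subset\mathbb B^m_{\mathbb Q_p}$, with Gauss point $\eta$. For coordinates $\tau,\xi$, write $u=-\log|\tau|$ and $w=-\log|\xi|$. For small $u_0>0$, put
$$B=\Sigma\times\{0<u\le u_0\},\qquad Z=\{(b,\xi)\in B\times\mathbb G_m:\ w/u\in\bar I\}.$$
Both spaces carry their overconvergent structure. The map
$$\varphi(\sigma,\tau,\xi)=(\sigma^p,\ (1+\tau)^p-1,\ \xi^p)$$
is finite étale from $Z\cap\{u\le u_0/p\}$ to $Z$, and multiplies $(u,w)$ by $p$.

Use the functions $\sigma_i=[s_i]$, $\tau=[1+t]-1$ and $\xi=[x]$, together with their Frobenius translates. They identify each compact radial piece of $\mathcal Y_{S\times A_{\bar I}}$ with the limit along $\varphi$ of the corresponding pieces of $Z$; compare [ABLRS25, §6.2]. The same holds for $\mathcal Y_S$ and $B$.

Apply Lemma 2.1.1 on a fundamental domain for Frobenius, and glue Frobenius pullbacks as in [ABLRS25, §7.2]. After decreasing $u_0$, we find that $\mathcal E$ comes from a vector bundle $M$ with integrable connection on $Z$, together with an isomorphism $\varphi^*M\cong M$. This $M$ is defined on a neighborhood of each compact part of $Z$.

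Let $B_u$ be the fiber of $B$ over $u$. We write $U\times J$ for the product of $U$ with the annulus $\{w\in J\}$.

**Lemma 4.1.1.** *Let $I\subset\bar I$ be open. Suppose that, for each $u$, restriction between nonempty compact intervals $J\subset uI$ induces quasi-isomorphisms of the complexes*
$$\Gamma^\dagger(B_u\times J,M)\xrightarrow{\ \theta\ }\Gamma^\dagger(B_u\times J,M)$$
*of overconvergent sections. Then $\mathcal E$ is radially constant on $I$.*

*Proof.* Let $I'$ be a half-open interval with closure in $I$. Over a compact piece of $\mathcal Y_S$, the object $\pi_!\mathcal E_{S\times A_{I'}}$ is a filtered colimit, over the levels of the tower, of pullbacks of the compactly supported direct image of $M$ on $\{w/u\in I'\}$. It suffices to show that this last object vanishes.

By (H4), we may pull it back to the dagger ring of a compact piece of $B$. There it defines a sheaf of solid modules on an interval of values of $u$. Its stalk at $u$ is its restriction to $B_u$, which vanishes by hypothesis and (H4). ∎

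### 4.2. Breaks

For $b\in B$, let $f_i(b,w)$ be the invariants of §3.1 for the fiber $M_b$, and put $F_k=f_1+\dots+f_k$. For $z\in\Sigma$, let $z_u\in B_u$ be the Gauss point above $z$.

Choose generators of $M$ on a box $\Sigma\times[u_1,u_2]\times[w_1,w_2]$, and embed $\bigwedge^kM$ as a direct summand of a free module. Lemma 3.2.2 then gives finite families $(g_{m,\nu})_\nu$ of analytic functions on the box such that
$$F_k(b,w)=\lim_m\tfrac1m\log\max_\nu|g_{m,\nu}|_{b,w}.\tag{4.1}$$
This formula remains valid after extension of scalars.

The next lemma is in the spirit of [KX10].

**Lemma 4.2.1.**

1. *For $b\in B_u$ we have $F_k(b,w)\le F_k(\eta_u,w)$. For each $z\in\Sigma$, the function $F_k(z_u,w)$ is convex in $(u,w)$.*
2. *After decreasing $u_0$, there are functions $\beta_i$ on $\bar I$ with $f_i(\eta_u,w)=u\,\beta_i(w/u)$. Each $\beta_1+\dots+\beta_k$ is convex with finitely many affine pieces, whose slopes lie in $\frac1{n!}\mathbb Z$.*
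3. *Given $(u,w)$, one can shrink $S$ so that $f_i(z_u,w)=f_i(\eta_u,w)$ for all $i$ and all $z\in\Sigma$.*

We call the $\beta_i$ the *breaks* of $\mathcal E$.

*Proof.* Part (1) follows from (4.1), since the logarithm of the norm of an analytic function has both properties.

For (2), note that $f_1$ is bounded on a fundamental domain for $\varphi$. By (D3), for small $u$ we get $f_1<c$ and $F_k(\eta_{u/p},w/p)=F_k(\eta_u,w)/p$. Along a ray, $F_k$ is therefore convex and tends to zero at the origin, so $F_k/u$ is monotone. It is also invariant under $u\mapsto u/p$, hence constant. The remaining assertions are (D4).

For (3), we may replace $M$ by its pushforward along a power of $\psi$, since by (D3) the new $f_i$ determine the old ones. So assume that every nonzero $f_i(\eta_u,w)$ exceeds $c$.

Choose a section $v$ of $M$ on a box which is cyclic at $(\eta_u,w)$, and a nontrivial relation $\sum g_i\theta^iv=0$ with analytic coefficients. After shrinking $S$, each $|g_i|_{z_u,w}$ is independent of $z$. By (D2), the $f_i$ exceeding $c$ are then independent of $z$. The others vanish by the inequality in (1) for the sum of all the $f_i$. ∎

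**Proposition 4.2.2.** *Let $I\subset\bar I$ be an open interval on which all the breaks are affine.*

1. *After shrinking $S$, the bundle $\mathcal E$ is radially constant on $I$.*
2. *If the breaks vanish on $I$, no shrinking is needed. If moreover $n>0$, there is an integer $e$ prime to $p$ such that $\mathcal H^0(\pi_*[e]^*\mathcal E|_{S\times A_I})\ne0$, where $[e](x)=x^e$.*

### 4.3. Proof of Proposition 4.2.2

A nonnegative affine function on $I$ is either zero or everywhere positive. Let $k$ be the number of positive breaks.

**Step 1. All fibers have the same radii.** Apply Lemma 4.2.1(3) at one interior point of the cone $\{w/u\in I\}$. For each $z\in\Sigma$ and each $j$, the convex function $F_j(z_u,w)$ is bounded above by the linear function $F_j(\eta_u,w)$, with equality at that point. Hence the two agree on the whole cone.

Now let $b\in B_u$ be any point, lying over $z$. Extend scalars to $\mathcal H(b)$, so that $b$ is given by $\tau=\tau_0$. For $0<\rho<1$, let $b_\rho$ be the maximal point of the disc $|\tau-\tau_0|\le\rho|\tau_0|$.

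View an analytic function $g$ on a box over $z$ as a Laurent series in $\tau$ over $F_w$. If it has $N$ zeros on the circle $|\tau|=e^{-u}$, then
$$\epsilon N\le\log|g|_{u+\epsilon}+\log|g|_{u-\epsilon}-2\log|g|_u,\qquad |g|_{b_\rho,w}\ge\rho^N|g|_u.$$
Take for $g$ a function attaining the maximum in (4.1) at $(z_u,w)$. Since $F_j$ is affine in $u$, the first inequality gives $N=o(m)$. The second then gives $F_j(b_\rho,w)\ge F_j(z_u,w)$.

For small $\rho$, the connection in the $\tau$-direction identifies $M_{b_\rho}$ with a scalar extension of $M_b$ near $w$. Together with Lemma 4.2.1(1), this proves
$$f_i(b,w)=u\,\beta_i(w/u)\qquad\text{for all } b\in B_u,\ w\in uI.\tag{4.2}$$
If the breaks vanish, (4.2) follows from Lemma 4.2.1(1) without shrinking $S$. No later step shrinks $S$.

From now on fix $u$ and a compact interval $J\subset uI$ of positive length. For an affinoid $U$ in the $(\sigma,\tau)$-space, define $\mathscr D_r(U\times J)$ as in §3.2, with coefficients in $\mathcal O(U\times J)$.

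**Step 2. Splitting off the acyclic part.** We claim that, over the product of a neighborhood of $B_u$ with $J$, there is a horizontal decomposition
$$M=M'\oplus M''$$
with the following properties. The operator $\theta$ is invertible on $M'$, locally on the base and on every subannulus. The fibers of $M''$ over points of $B$ are Robba.

Fix $b\in B_u$. By (4.2) and (D5), $M_b=M'_b\oplus M''_b$, where $M''_b$ is Robba and $M'_b$ has rank $k$. Let $P$ be one of
$$M'_b,\qquad\mathrm{Hom}(M'_b,M''_b),\qquad\mathrm{Hom}(M''_b,M'_b).$$
By (D1), the $f_i$ of $P$ are positive and affine. By (D5), every extension of the trivial module by $P$ on an open subannulus splits. So $\theta$ is bijective on the sections of $P$ over such an annulus.

Choose a basis of $P$ near $J$, and choose $r<1$ such that all the $f_i$ of $P$ exceed $-\log r$ on $J$. For each $w\in J$, Lemma 3.2.1 writes $\theta^{-1}=\sum C_jD_j$ over $F_w$. Since $D_j\xi^i=\binom ij\xi^i$, we have
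$$C_j=\sum_{i=0}^j(-1)^{j-i}\binom ji\,\xi^{-i}\,\theta^{-1}(\xi^i\cdot\mathrm{id}).$$
So the $C_j$ are analytic and independent of $w$. The estimates at the two endpoints of $J$ show that $\theta$ is invertible over $\mathscr D_r(\{b\}\times J)$.

As $U$ runs through the affinoid neighborhoods of $b$, the rings $\mathcal O(U\times J)$ have dense image in $\mathcal O(\{b\}\times J)$, and their norms decrease to the norm on the fiber. Invertibility over $\mathscr D_r$, with a bound on the inverse, therefore persists on a small $U$ and under small changes of the connection matrix.

Approximate a basis adapted to $M'_b\oplus M''_b$ by a basis of $M$ on $U\times J$. We obtain a block matrix $(N_{ij})$ whose off-diagonal blocks are as small as we wish. The graph of a matrix $Y$ is $\theta$-stable exactly when
$$\theta Y+N_{11}Y-YN_{22}=YN_{21}Y-N_{12}.$$
The operator on the left has a bounded inverse, so the contraction principle gives a small solution. The symmetric equation gives a complement. Hence $M=M'\oplus M''$ on $U\times J$, and $\theta$ is invertible over $\mathscr D_r(U\times J)$ on $M'$ and on both Hom modules.

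At any $b'\in U\cap B$, this decomposition induces the canonical one, by (4.2) and the converse in Lemma 3.2.1. Two such local decompositions agree near $b'$, because $\theta$ is injective near $b'$ on the modules of maps between their opposite summands. They therefore glue over a neighborhood of $B_u$.

Finally, the derivative of the projector in a base direction is off-diagonal and commutes with $\theta$, so it vanishes. The decomposition is thus horizontal, which proves the claim.

By Tate acyclicity, $M'$ contributes nothing to the complexes of Lemma 4.1.1. It remains to treat $M''$. Let $d=n-k$ be its rank.

**Step 3. The exponents are rational.** Extend scalars to $\mathcal H(\eta)$ and adjoin $\mu_{p^\infty}$. We carry out Dwork's construction of exponents [Dwo97] on a small box $[u-\epsilon,u+\epsilon]\times J$, keeping $\tau$ as a variable.

By (D1) at the four corners, $|\zeta^*|\le p^{O(m)}$ on the box for $\zeta\in\mu_{p^m}$. Start with $d$ sections $v_{0,i}$ of $M''$ which are independent at the center. Given $\mu_{p^m}$-eigenvectors $v_{m,i}$, decompose each of them under $\mu_{p^{m+1}}$. By multilinearity, we can choose components $v_{m+1,i}$ so that the norm of their wedge product at the center does not decrease.

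Each $v_{m,i}$ is an eigenprojection of $v_{0,i}$, so it has norm at most $p^{O(m)}$. The logarithm of the norm of the wedge product is convex, at most $O(m)$ on the box, and bounded below at the center. It is therefore at least $-O(m)$ on the whole box.

The eigencharacters thus define one tuple $\alpha\in\mathbb Z_p^d$ which is an exponent of $M''_{\eta_{u'}}$ for all $u'$ near $u$. So the weak equivalence class of the exponent is locally constant in $u$, hence constant. On the other hand, $M''_{\eta_{u/p}}$ is the Frobenius pullback of $M''_{\eta_u}$, and has exponent $p\alpha$. By (D6), $\alpha$ is rational.

Choose $e$ prime to $p$ with $e\alpha\in\mathbb Z^d$. The complexes of Lemma 4.1.1 are direct summands of those obtained after pullback along $\xi\mapsto\xi^e$. We make this pullback. Then, over an extension of $\mathcal H(\eta_u)$, the module $M''_{\eta_u}$ has a basis in which $\theta$ has a constant nilpotent matrix. We call it the *Fuchs basis*.

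**Step 4. Unipotence overconverges.** We use Dwork's operators and interpolation of norms, as in [Ked06]. Put
$$R_\epsilon=\mathbb Q_p\langle e^{-\epsilon}\sigma,\,e^{-\epsilon}y\rangle/(yH-1)\ \widehat\otimes\ \mathcal O\big(\{e^{-u-\epsilon}\le|\tau|\le e^{-u+\epsilon}\}\big).$$
For $\epsilon>0$, these rings define a basis of neighborhoods $U_\epsilon$ of $B_u$.

Fix a monomial order compatible with degree. The monomials not divisible by the leading monomial of $yH$ form an orthogonal basis of every $R_\epsilon$. Hence $R_\epsilon$ injects into $\mathcal H(\eta_u)$, the norm $|\cdot|_0$ is the norm at $\eta_u$, and
$$|\cdot|_{\lambda\epsilon}\le|\cdot|_0^{1-\lambda}\,|\cdot|_\epsilon^\lambda\qquad(0\le\lambda\le1).\tag{4.3}$$
The same inequality holds for Laurent series in $\xi$.

Consider the polynomials
$$Q_l(T)=\prod_{0<|i|\le l}(1-T/i),\qquad P_l=1-(1-Q_l^d)^d.$$
They are integer-valued, of degree $O(l)$. We have $P_l\equiv1$ modulo $T^d$, and $P_l\equiv0$ modulo $(T-i)^d$ for $0<|i|\le l$. The derivatives of $P_l$ of order less than $d$ are $O(l^d)$ on $\mathbb Z_p$.

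Let $J_1$ be a compact interval in the interior of $J$, and let $v$ be a section of $M''$ on $U_\epsilon\times J$. We have two estimates.

- Since $P_l(\theta)$ is an integral combination of the $D_j$ with $j=O(l)$, we have $|P_l(\theta)v|_\epsilon=O(C^l)$ for some constant $C$.
- Write $v=\sum v^{(i)}\xi^i$ in the Fuchs basis. Then $P_l(\theta)v-v^{(0)}$ involves only terms with $|i|>l$. So it is $O(\kappa^l)$ on $\{\eta_u\}\times J_1$, for some $\kappa<1$.

By (4.3), $P_l(\theta)v$ converges on $U_{\lambda\epsilon}\times J_1$ for some $\lambda>0$ independent of $v$. Its limit restricts to $v^{(0)}$, and is therefore killed by $\theta^d$.

Put $R=R_{\lambda\epsilon}$, and let $N$ be the module of sections of $M''$ on $U_{\lambda\epsilon}\times J_1$. The submodule generated by $\ker\theta^d$ is stable under the full connection, so the quotient of $N$ by it is locally free. Applying the preceding paragraph to all the $\xi^{-i}v$ shows that this quotient vanishes over $\eta_u$. By connectedness it is zero.

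Choose a finitely generated $\theta$-stable $R$-submodule $N_0\subset\ker\theta^d$ which generates $N$. The surjection
$$N_0\otimes_R\mathcal O(U_{\lambda\epsilon}\times J_1)\to N$$
is injective, by uniqueness of Laurent expansions in the Fuchs basis. In particular $N_0$ is a direct summand of the flat $R$-module $N$, so it is projective.

For $i\ne0$, the operator $\theta$ is invertible on $N_0\xi^i$, and the norm of its inverse grows at most polynomially in $|i|$. These inverses assemble to a continuous operator on overconvergent sections. Hence, for every compact interval in the interior of $J_1$, the complex of Lemma 4.1.1 for $M''$ is homotopy equivalent to
$$[N_0\xrightarrow{\ \theta\ }N_0]\otimes_R\mathcal O^\dagger(B_u).\tag{4.4}$$
This complex does not depend on the interval. As $J_1\subset uI$ is arbitrary, radial constancy follows from Lemma 4.1.1.

For the last assertion of (2), note that $[e]^*\mathcal E$ also has vanishing breaks. Its direct image is therefore perfect by Corollary 2.2.3. Its fiber at a point above $\eta_u$ contains the fiber of (4.4) as a direct summand. The latter has nonzero $H^0$, because $\theta$ is nilpotent on $N_0$. ∎

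## 5. The finiteness theorem

Let $K$ be a non-archimedean local field with residue field $k$ of characteristic $p$. A *generic tube* in $\mathbb B^m_K$ is a subset $\{|h|=1\}$, where $h$ is a polynomial over $\mathcal O_K$ with nonzero reduction $\tilde h$. It depends only on $\tilde h$. An object of $\mathcal D(\mathbb B^m)$ is *generically perfect* if it is perfect on some generic tube.

### 5.1. Relative curves

**Proposition 5.1.1.** *Let $T=\{|g|=1\}\subset\mathbb B^{m+1}$ be a generic tube, with $g$ divisible by all the coordinates $s_1,\dots,s_m,x$. Let $\pi\colon T\to\mathbb B^m$ be the projection forgetting $x$. If $\mathcal E$ is perfect on $T$, then $\pi_*\mathcal E$ is generically perfect.*

*Proof.* By (H3) we may assume that $\mathcal E$ is an HK bundle.

Suppose first that $K$ has characteristic zero. By descent and base change, we may adjoin to the base $\mu_{p^\infty}$ and all $p$-power roots of the $s_i$. We may also adjoin all $p$-power roots of $x$, since $\pi_*\mathcal E$ is a direct summand of the new direct image. The resulting perfectoid space tilts to the perfection of the tube $\{|\tilde g|=1\}$ over a field $k'((t))$. By (H1), we are reduced to characteristic $p$.

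We may then take $g$ with coefficients in the residue field. Choose a generic tube $S$ on which the leading coefficient of $g$ in $x$ has absolute value one. The function
$$y=x+g^{-p}$$
defines a finite étale map $T\times_{\mathbb B^m}S\to S\times\mathbb B^1$. Indeed, $x$ satisfies $g^p(x-y)+1=0$, whose leading coefficient and derivative are units. Pushing forward along this map, and along the extension of residue fields, we reduce to $K=\mathbb F_p((t))$ and $T=S\times\mathbb B^1$, with $S$ as in Section 4.

By Lemma 2.1.1, $\mathcal E$ extends to the disc of radius $|t|^{-\delta}$ for some $\delta>0$. By Lemma 4.2.1(2), after decreasing $\delta$, its breaks are affine on $(-\delta,0)$. By Proposition 4.2.2, after shrinking $S$, it is radially constant there.

For $0<a<\delta$, let $T_a$ and $T_a^\circ$ be the closed and open relative discs of radius $|t|^{-a}$. The object $\pi_!\mathcal E_{T_a^\circ}$ is independent of $a$, hence perfect by Lemma 2.2.1. The direct image of the circle $T_a\setminus T_a^\circ$ is perfect by Corollary 2.2.3. So $\pi_*\mathcal E_{T_a}$ is perfect.

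Finally, $T_a\setminus T=S\times A_{[-a,0)}$ contributes nothing, so $\pi_*\mathcal E_{T_a}\cong\pi_*\mathcal E_T$. ∎

### 5.2. Generic perfectness

Let $V\subset\mathbb A^r_K$ be a smooth closed subscheme. For $I\subset\{1,\dots,r\}$, let $\pi_I\colon V\to\mathbb A^I$ be the coordinate projection. We say that $V$ is in *general position* if every $\pi_I$ is smooth over a dense open subset of $\mathbb A^I$, where empty fibers are allowed.

**Theorem 5.2.1.** *Let $V$ be in general position, $X=V^{\rm an}\cap\mathbb B^r$, and $\mathcal E$ perfect on $X$. Then $\pi_{I*}\mathcal E\in\mathcal D(\mathbb B^I)$ is generically perfect for every $I$.*

*Proof.* We may assume that $\mathcal E$ is an HK bundle. By Lemma 2.1.1, it extends to an open neighborhood $U_1$ of $X$ in $V^{\rm an}$. Choose an open neighborhood $U_0$ of $X$ with compact closure in $U_1$.

For $g\in\mathcal O_K[x_1,\dots,x_r]$, put $X_g=X\cap\{|g|=1\}$. Let $\mathcal C\subset\mathcal D(X)$ be the stable subcategory generated by the $\mathcal E_{X_g}$. It is closed under $F\mapsto F_{X_g}$. We prove by descending induction on $\#I$ that $\pi_{I*}F$ is generically perfect for all $F\in\mathcal C$.

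If $\#I=r$, a small generic tube is either contained in $X_g$ or disjoint from it, and the claim follows.

Now let $j_1,\dots,j_l$ be the elements outside $I$, and let $F_0=\mathcal E_{X_g}$. We construct $F_1,\dots,F_l\in\mathcal C$ successively.

By induction, the direct image of $F_{i-1}$ on $\mathbb B^{I\cup\{j_i\}}$ is perfect on a generic tube $\{|g_i|=1\}$. We may assume that $g_i$ is divisible by all the coordinates of $\mathbb B^{I\cup\{j_i\}}$, and that its nonzero coefficients are units. Put
$$F_i=\mathrm{fib}\big(F_{i-1}\to(F_{i-1})_{X_{g_i}}\big).$$
By proper base change and Proposition 5.1.1, the cone of $\pi_{I*}F_i\to\pi_{I*}F_{i-1}$ is generically perfect.

We obtain $F_l=\mathcal E_W$, where
$$W=X_g\cap\{|g_1|<1,\dots,|g_l|<1\}.$$
The map
$$\pi_{I!}\mathcal E_W\to\pi_{I!}\mathcal E_{X_g}\tag{5.1}$$
has perfect cone over some generic tube $S=\{|h|=1\}\subset\mathbb B^I$. Write $V_S$ and $W_S$ for the preimages of $S$ in $V^{\rm an}$ and in $W$.

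*Claim. After shrinking $S$, the set $W_S$ is open in $V_S$.*

Arrange that the leading coefficient of each $g_i$ in $x_{j_i}$ has absolute value one on $S$. Then $|g_i|<1$ forces $|x_{j_i}|\le1$. So the open subset
$$W'=V_S\cap\{|g_1|<1,\dots,|g_l|<1\}$$
is contained in $X$.

The algebra $k[x_1,\dots,x_r][1/\tilde h]/(\tilde g_1,\dots,\tilde g_l)$ is finite over $k[x_I][1/\tilde h]$, so its generic fiber is Artinian. After shrinking $S$, a power of $\tilde g$ therefore generates the same ideal as an idempotent $\tilde\varepsilon$. For a lift $\varepsilon$ of $\tilde\varepsilon$, we get $W_S=W'\cap\{|1-\varepsilon|<1\}$. This proves the claim.

Shrink $S$ further so that $V_S\to S$ is smooth. Over $S$, the set $W$ is open in $U_0$, and $X_g$ is closed in $U_1$. Hence (5.1) factors over $S$ as
$$\pi_{I!}\mathcal E_W\to\pi_{I!}\mathcal E_{U_0}\to\pi_{I!}\mathcal E_{U_1}\to\pi_{I!}\mathcal E_{X_g}.$$
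By Lemma 2.2.1, its target is perfect on $S$. ∎

### 5.3. Proof of the finiteness theorem

*Proof of Theorem 1.1.1.* By Mayer–Vietoris for a finite affinoid cover, we may assume that $X$ is affinoid.

Suppose that $X$ is smooth. By Elkik's algebraization theorem [Elk73, Théorème 7], $X\cong V^{\rm an}\cap\mathbb B^r$ for a smooth closed subscheme $V\subset\mathbb A^r_K$.

We put $V$ in general position. Consider a component of dimension $d$, and an integer $m\le d$. The linear maps $\mathbb A^r\to\mathbb A^m$ which are not surjective on a given tangent space have codimension $d-m+1$. So the critical locus of a general linear map has dimension at most $m-1$, and does not dominate $\mathbb A^m$. For $m>d$, the component itself does not dominate $\mathbb A^m$. As $\mathrm{GL}_r(\mathcal O_K)$ is Zariski dense in $\mathrm{GL}_r$ and preserves $\mathbb B^r$, we may assume that $V$ is in general position. Theorem 5.2.1 for $I=\emptyset$ now gives the result.

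In characteristic zero, we treat general $X$ by induction on the dimension. We may assume that $X$ is reduced. By [Tem08], there is a proper morphism $X'\to X$ with $X'$ smooth, which is an isomorphism outside a nowhere dense Zariski closed subspace $Y$ with nowhere dense preimage $Y'$. Excision identifies the cone of $f_*\mathcal E\to f_*\mathcal E_Y$ with the corresponding cone for $(X',Y')$. The theorem is known for $X'$, $Y'$ and $Y$, so it holds for $X$. ∎

*Proof of Corollary 1.1.2.* Part (1) follows from Theorem 1.1.1, (H3) and [ABLRS25, Theorem 7.1.1].

For (2), Hauck [Hau26, §1.3] constructs a functor from de Rham local systems on $X'$ to vector bundles on its syntomification, with compatible Hyodo–Kato and de Rham realizations. So $D_{\rm dR}(\mathbb L)$ is the pullback to $X'^{\rm dR}$ of an HK bundle $\mathcal E$.

Since de Rham stacks commute with fiber products,
$$X^{\rm dR}=X^{\rm HK}\times_{K^{\rm HK}}\mathrm{GSpec}(K).$$
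By base change and (H4), $R\Gamma_{\rm dR}(X^\dagger,D_{\rm dR}(\mathbb L))$ is the fiber of the perfect complex $f_*\mathcal E|_X$. Taking this fiber is $t$-exact. ∎

## 6. Punctures and the six operations

In this section the base field has characteristic zero. The tilt of an annulus then carries an additional automorphism, which bounds the breaks.

### 6.1. A bound on the breaks

Let $S$ be the unit torus of dimension $m$ over $\mathbb Q_p$, and $\mathcal E$ an HK bundle of rank $n$ on $S\times\mathbb D^\times$. Adjoin $\mu_{p^\infty}$ and the $p$-power roots of all the coordinates, and tilt. We obtain an HK bundle $\mathcal E^\flat$ on the product of the unit torus with $A_{(0,\infty)}$ over $\mathbb F_p((t))$. Here $1+t$ is a compatible system of primitive $p$-power roots of unity.

The bundle $\mathcal E^\flat$ is invariant under the deck transformation
$$\gamma\colon x\mapsto(1+t)x.$$
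On the decompletion of §4.1, $\gamma$ acts by $\xi\mapsto(1+\tau)\xi$. By Lemma 2.1.1, $\gamma^*M\cong M$ for small $u$, compatibly with Frobenius. We define the breaks of $\mathcal E$ to be those of $\mathcal E^\flat$.

**Proposition 6.1.1.** *Let $a>0$ be irrational.*

1. *We have $\beta_1(a)\le((2n)!)^2$.*
2. *If $\beta_1(a)>0$, then some break of $(1\oplus\mathcal E)^{\otimes2n}$ at $a$ lies in $\mathbb Q+\mathbb Q^\times a$.*

*Proof.* By Lemma 4.2.1(3), the breaks at $a$ of both bundles can be computed at a Teichmüller point of $\Sigma$. We may therefore assume that $m=0$, with $\mathbb F_p$ replaced by a finite field $\mathbb F_q$.

Let $L$ be the completion of $\mathbb F_q(t,x)$ for the valuation with $v(t)=1$ and $v(x)=a$. Let $\mathcal R_L$ be its Robba ring, which consists of the Laurent series in $\tau,\xi$ converging on the ray $w=au$ for small $u$.

Kedlaya's monodromy theorem for fake annuli [Ked07] states that a $(\varphi,\nabla)$-module over $\mathcal R_L$ becomes a successive extension of constant ones over $\mathcal R_{L'}$, for some finite Galois extension $L'/L$. Replace $M$ by its semisimplification over $\mathcal R_L$. This affects neither the breaks nor the $\gamma$-invariance. Then
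$$M=(V\otimes\mathcal R_{L'})^{\mathrm{Gal}(L'/L)},$$
where $V$ is an $n$-dimensional semilinear representation over an unramified extension of $\mathbb Q_p$. We may assume that the inertia group acts faithfully on $V$.

Let $L_0$ be the completed compositum of $L$, $\mathbb C_p^\flat$ and $x^{1/e}$. Choose $e$ prime to $p$ so that $P=\mathrm{Gal}(L'L_0/L_0)$ is a $p$-group.

The character $\chi_V$ of $P$ takes values in $\mathbb Q_p^{\rm un}\cap\mathbb Q(\mu_{p^\infty})=\mathbb Q$, hence in $\mathbb Z\cap[-n,n]$. The virtual character $\prod_{j=-n}^{n-1}(\chi_V-j)$ is supported at the identity, where its value is $(2n)!$. Therefore:

- $|P|$ divides $(2n)!$;
- every irreducible representation of $P$ occurs in $(1\oplus V)^{\otimes2n}$.

Let $\Omega$ be a completed algebraic closure of $L_0$. For $b>0$, let $\Delta_b$ be the disc $|y-1|\le|t|^b$ over $\Omega$. It maps to $\mathcal M(L_0)$ by $x\mapsto xy$.

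*Claim. If $L'/L$ splits over $\Delta_b$, then $\beta_1(a)\le b$.*

Indeed, the cover $\mathcal Y_{L'}\to\mathcal Y_L$ then splits over $\mathcal Y_{\Delta_b}$. This cover is the perfection of the one defined by $\mathcal R_{L'}$. The fiber of $\mathcal Y_{\Delta_b}$ over a point of $\mathcal Y_\Omega$ of radius $u$ is the limit, for large $j$, of the discs
$$|[y]^{1/p^j}-1|\le e^{-bu/p^j}.$$
The splitting descends to one of these discs. So the differential module $\mathcal R_{L'}$, and hence $M$, has $f_1\le bu/p^j$ at $(u/p^j,au/p^j)$. This proves the claim.

To prove (1), we untilt. The completed perfection of $L_0$ is the tilt of the completion of $E_\infty=E_0(x^{1/p^\infty})$, where $E_0$ is a completion of $\mathbb C_p(x^{1/e})$. The group $\mathrm{Gal}(E_\infty/E_0)\cong\mathbb Z_p$ is generated by $\gamma$.

Let $E'/E_\infty$ correspond to $L'L_0/L_0$. Since $M$ is $\gamma$-invariant, $E'$ is Galois over $E_0$. Its Galois group is a pro-$p$ extension of $\mathbb Z_p$ by $P$. Let $E''$ be the fixed field of a lift of $\gamma$. Then $E'=E''E_\infty$, and $E''/E_0$ is a tower of $l$ cyclic extensions of degree $p$, where $|P|=p^l$.

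By Kummer theory, a cyclic étale cover of degree $p$ of a closed disc over $\Omega^\sharp$ splits on the concentric disc of relative radius $|p|^2$. Starting from the disc $|y-1|\le|p|$, we find that $E''/E_0$ splits on $|y-1|\le|p|^{2l+1}$.

On the untilt of $\Delta_{p^{2l}}$ we have $|y^{1/p^{2l}}-1|\le|p|$, and hence $|y-1|\le|p|^{2l+1}$. The claim gives $\beta_1(a)\le|P|^2$, which proves (1).

For (2), assume $\beta_1(a)>0$. The claim shows that $P\ne1$, so $P$ has a character $\chi$ of order $p$. After a finite extension of $\mathbb F_q((t))$ and adjoining $x^{1/e}$, the Galois group acts on $V$ through $P$. Enlarging this finite extension, possibly inseparably, we may write the Artin–Schreier class of $\chi$ as a finite sum
$$\phi=c_0+\sum_\lambda c_\lambda x^\lambda,\qquad\lambda\in\tfrac1e\mathbb Z,\quad p\nmid e\lambda,\quad v(c_\lambda x^\lambda)<0.$$
The sum over $\lambda$ is nonempty. As $a$ is irrational, it has a unique dominant term $c_\lambda x^\lambda$.

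The corresponding subquotient of $(1\oplus M)^{\otimes2n}$ is Dwork's module $\exp(\varpi\tilde\phi)$, where $\varpi^{p-1}=-p$ and $\tilde\phi$ lifts $\phi$ term by term. On the generic disc with coordinate $\xi(1+Y)$, the nonconstant part of $\tilde\phi$ is dominated by $\lambda\tilde c_\lambda\xi^\lambda Y$. The break of this module is therefore $-v(c_\lambda)-\lambda a$, which has the required form. ∎

### 6.2. Quasi-unipotence at a puncture

**Theorem 6.2.1.** *Let $S$ be a smooth quasi-compact rigid space over a finite extension of $\mathbb Q_p$, and $\mathcal E$ an HK bundle on $S\times\mathbb D^\times$. After shrinking the disc, the following hold.*

1. *The bundle $\mathcal E$ is radially constant.*
2. *For some $N\ge1$, its pullback along $x\mapsto x^N$ is a successive extension of HK bundles pulled back from $S$.*

*Proof.* Assume first that $S$ is the unit torus over $\mathbb Q_p$. Put $\mathcal F=(1\oplus\mathcal E)^{\otimes2n}$.

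By Proposition 6.1.1(1) and continuity, the breaks of $\mathcal E$ are bounded on $(0,\infty)$, and hence so are those of $\mathcal F$. Their partial sums are convex, with slopes in a discrete subgroup of $\mathbb R$. So all the breaks of $\mathcal F$ are constant on some half-line.

A given real number lies in $\mathbb Q+\mathbb Q^\times a$ for only countably many $a$. By Proposition 6.1.1(2), $\beta_1(a)=0$ for all but countably many $a$ on this half-line. By continuity, the breaks of $\mathcal E$ vanish on the whole half-line. We shrink the disc accordingly.

By Proposition 4.2.2, $\mathcal E^\flat$ is radially constant. After an arc-cover of the base, the direct images of $\mathcal E$ are direct summands of those of $\mathcal E^\flat$. This proves (1). Since vanishing of the breaks passes to subquotients and to Kummer pullbacks, these are radially constant too.

For (2), assume $n>0$ and take $e$ as in Proposition 4.2.2(2). Compute direct images on a circle, using Corollary 2.2.3. The direct image of $[e]^*\mathcal E^\flat$ is the colimit of the pullbacks of the perfect complexes $\pi_*[ep^j]^*\mathcal E$. Testing on a fiber, one of these has nonzero $\mathcal H^0$. Replace $\mathcal E$ by the corresponding Kummer pullback.

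The adjunction map
$$\pi^*\mathcal H^0(\pi_*\mathcal E)\to\mathcal E\tag{6.1}$$
is injective. Indeed, by (H3) this can be checked on the de Rham fiber at a classical point. There it is the evaluation of the horizontal sections of a connection on a geometrically connected annulus. Induction on the rank, applied to the cokernel, proves (2).

Now let $S$ be general. By Achinger [Ach17, Proposition 6.10], an affinoid which is étale over $\mathbb B^m$ admits a finite étale map to $\mathbb B^m$. Moreover, $\mathbb B^m$ is covered by finitely many translates of the unit torus. So $S$ is covered by finitely many affinoids, each with a finite étale map $g$ to the unit torus over $\mathbb Q_p$.

Over each of them, $\mathcal E$ is a direct summand of $g^*g_*\mathcal E$. This gives (1). Property (2) says that, after a Kummer pullback, the filtration obtained by iterating (6.1) is exhaustive. This filtration is functorial and commutes with base change. It therefore passes to direct summands and glues. ∎

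### 6.3. The six operations

*Proof of Theorem 1.2.2.* Stability under $f^*$ and $\otimes$ is clear.

*The functor $f_!$.* The case of an immersion is clear. By stratifying and factoring $f$, we reduce to the projection $\mathbb A^1_S\to S$. By Noetherian induction and base change, it suffices to show that $f_!F$ is perfect over a dense open subset of $S$.

After shrinking $S$ and passing to a finite étale cover, we may assume that $S$ is smooth. We may also assume that $F$ is perfect along finitely many disjoint sections and on their complement $U$. It remains to treat $F=\mathcal E_U$ for an HK bundle $\mathcal E$.

Perfectness can be checked over the affinoids $S'\subset S^{\rm an}$. Over such an $S'$, let $U_r\subset U^{\rm an}$ be the complement of the closed discs of radius $r$ around the sections and around infinity. By Theorem 6.2.1(1), the map $f_!\mathcal E_{U_r}\to f_!\mathcal E_U$ is an isomorphism for all small $r$. By Lemma 2.2.1, these objects are perfect.

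*The functor $f_*$.* We follow Deligne's proof of [Del77, Théorème 1.9]. By Nagata compactification and the case of $f_!$, it suffices to treat open immersions. This is the case $S=\mathrm{Spec}\,K$ of the following statement, which we prove by induction on $d$.

> Let $S$ be an integral $K$-variety and $j\colon U\to Y$ an open immersion of separated $S$-schemes of finite type. Suppose that the generic fiber of $U$ has dimension at most $d$. If $F$ is constructible on $U$, then $j_*F$ is constructible over a dense open subset of $S$.

The case of an empty generic fiber is trivial. Throughout, we shrink $S$ freely.

Cover $Y$ by affine opens, and embed each of them in an affine space over $S$. Apply the induction hypothesis to each coordinate projection to $\mathbb A^1_S$. This shows that $j_*F$ is constructible outside a closed subscheme $i\colon Y_1\to Y$ which is finite étale over $S$.

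Suppose that $a\colon U\to S$ is smooth and that $F$ is perfect. The question is local on $Y$, so we may assume that $Y$ is affine, and then compactify it. Thus we may assume that $b\colon Y\to S$ is proper. Pushing forward the excision triangle for $Y_1$ gives
$$b_!(j_*F)_{Y\setminus Y_1}\to a_*F\to(bi)_*i^*j_*F.$$
The first term is constructible. By cohomological smoothness, the second is dual to the constructible object $a_!(F^\vee\otimes a^!1)$. Both are therefore perfect after shrinking $S$, and so is the third. Since $bi$ is finite étale, $i^*j_*F$ is perfect. Hence $j_*F$ is constructible.

In general, we may assume that $U$ is reduced. Choose a dense open $v\colon U'\to U$ which is smooth over $S$ and on which $F$ is perfect. By the case just treated, $v_*v^*F$ and $j_*v_*v^*F$ are constructible. The cone of $F\to v_*v^*F$ is then constructible, and its support has smaller generic fiber dimension. The induction hypothesis applies to this cone, which completes the induction.

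*The remaining functors.* For a closed immersion $i$ with open complement $j$, the triangle
$$i_*i^!F\to F\to j_*j^*F$$
shows that $i^!$ preserves constructibility. Locally, any $f$ is a closed immersion followed by a smooth map, so the same holds for $f^!$.

Finally, constructible objects are generated by the $k_!\mathcal E$, with $k$ an immersion and $\mathcal E$ perfect. For these,
$$\underline{\rm Hom}(k_!\mathcal E,G)=k_*(\mathcal E^\vee\otimes k^!G),$$
which is constructible whenever $G$ is. ∎
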